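# Weight modules of subregular W-algebras: rigidity, the Verlinde formula and a Kazhdan–Lusztig correspondence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be the simple subregular W-algebra of $\mathfrak{sl}_n$ at a nondegenerate admissible level. We classify its simple weight modules and prove that its finitely generated weight modules form a rigid braided tensor category. We identify this category with the Yetter–Drinfeld modules over an explicit Nichols algebra and compute the fusion rules of standard modules. The case $n=3$ proves the Verlinde conjecture of Fehily and Ridout for the Bershadsky–Polyakov minimal models.

## 1. Introduction

Fix $n\ge2$ and $k=-n+t$, where $t=u/v$ with coprime integers $u,v\ge n$. Let $V$ and $W$ be the simple subregular and principal W-algebras of $\mathfrak{sl}_n$ at level $k$. Thus $V=L_k(\mathfrak{sl}_2)$ for $n=2$, and $V$ is the Bershadsky–Polyakov minimal model $\mathsf{BP}(u,v)$ for $n=3$. Put
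$$\alpha=t-1,\qquad \beta=\frac{(n-1)\alpha}{2},\qquad \varepsilon=\frac{(n-1)\alpha-1}{n}\neq0 .$$

The algebra $V$ has a Heisenberg field $J$ of level $\varepsilon$. Eigenvalues of $J_0$ are called *charges*. A *weight module* is a $V$-module on which $J_0$ is semisimple and each charge space is a lower-bounded sum of finite-dimensional generalised $L_0$-eigenspaces. Let $\mathcal C$ be the category of finitely generated weight modules. It is not semisimple and has uncountably many simple objects.

Inverse hamiltonian reduction embeds $V$ in $A=W\otimes\Pi$, where $\Pi$ is the half-lattice vertex algebra. The simple weight $A$-modules are the *standard modules*
$$N_{\ell,j}=N\otimes\Pi_{\ell,j},$$
where $N$ is a simple $W$-module, $\ell\in\mathbb Z$ is the *degree* and $j\in\mathbb C/\mathbb Z$ is the charge. Their finite direct sums form a semisimple braided category $\mathcal D$ of $A$-modules.

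The simple $W$-modules are the $W(r,s)$, with $r,s$ dominant integral weights of levels at most $u-n$ and $v-n$. For $N=W(r,s)$, let $\xi_1(N),\dots,\xi_n(N)$ be the coordinates, with sum zero, of $(r+\rho)-t(s+\rho)$. Set $\Lambda^0=\Lambda^n=W$. For $0<d<n$, set $\Lambda^d=W(0,\omega_d)$ if $v>n$, and $\Lambda^d=0$ if $v=n$.

**Theorem.**

1. *Every object of $\mathcal C$ has finite length. Taking socles is a bijection from standard modules to simple weight $V$-modules. The module $N_{\ell,j}$ is simple over $V$ if and only if $j+\varepsilon\ell-\beta-\xi_i(N)\notin\mathbb Z$ for all $i$, and it is then projective.*

2. *$\mathcal C$ is a rigid braided tensor category under the fusion product $\boxtimes$ defined by intertwining operators.*

3. *Let $X=\Lambda^1_{-1,0}$ if $v>n$, and $X=W_{-n,0}$ if $v=n$. The Nichols algebra of $X$ in $\mathcal D$ is $B=\bigoplus_{d=0}^n\Lambda^d_{-d,0}$, and there is a braided tensor equivalence*
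$$\mathcal C\simeq{}^B_B\mathcal{YD}(\mathcal D).$$

4. *The product $N_{\ell,j}\boxtimes \tilde N_{\ell',j'}$ has a filtration with quotients*
$$(\Lambda^d\boxtimes_W N\boxtimes_W \tilde N)_{\ell+\ell'-d,\;j+j'},\qquad 0\le d\le n .$$
*It splits when all standard modules occurring in these quotients are simple over $V$.*

**Corollary.** *The standard Verlinde formula for $\mathsf{BP}(u,v)$, [FR, Conjecture 1], holds for all coprime $u,v\ge3$. So do the exactness and rigidity conjectured with it.*

### Previous results

For $n=2$ the theorem is known through a series of papers:

- the classification is due to Arakawa–Creutzig–Kawasetsu [ACK];
- the tensor structure is due to Creutzig [C1];
- rigidity is due to Creutzig–McRae–Yang [CMY2] and Nakano–Orosz Hunziker–Ros Camacho–Wood [NORW];
- the fusion rules are in [C2, NORW];
- part 3 is due to Creutzig–Lentner [CL], who interpret it as a Kazhdan–Lusztig correspondence with a partially semisimplified quantum $\mathfrak{sl}_{2|1}$.

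For $n=3$, the simple modules were classified in [FKR, AKR2] and the fusion rules were predicted in [FR]. For general $n$, Fehily [F] constructed the embedding $V\subset A$. To my knowledge, parts 2–4 were open for every $n\ge3$, apart from special levels tied to the $\beta\gamma$ system and the singlet algebras (see [AW, CMY3, CLR]).

We use two recent general theorems: Huang's tensor structure on $C_1$-cofinite modules [H2] and McRae's rigidity criterion [Mc]. Neither applies directly, since standard modules are not $C_1$-cofinite over $V$, and neither determines fusion rules.

### Method

The proof is uniform in $n$ and has three new ingredients:

- a bound on the pole order of one commutative field in a fusion product (§3);
- a large-momentum argument proving $C_1$-cofiniteness over the charge-zero subalgebra (§4);
- a computation of $B$ from the zeros of a Hopf link (§7).

The passage through a relative Drinfeld centre follows the strategy of [CLR, CL]. The use of induction to compute fusion rules is from [C2]. The localisation in §3 adapts an idea of Mathieu [Ma].

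## 2. Results used

**The algebra $V$.** We use the conformal vector for which $J$ is primary. By [KW], $V=\bigoplus_qV_q$ is strongly generated by fields $E,F$ of charges $1,-1$ and weight $n/2$, together with neutral fields of weights $1,\dots,n-1$. It is self-contragredient. We write $M'$ for the contragredient of $M$, defined using $e^{\pi iL_0}$ when $n$ is odd.

**The half-lattice algebra.** Let $\mathfrak h$ have an orthogonal basis $a,b$ with $\langle b,b\rangle=-\langle a,a\rangle=\varepsilon$, and put $c=(b-a)/\varepsilon$. Let $\Pi_{\ell,j}$ be the sum of the Fock modules $\mathcal F_\lambda$ with $\langle c,\lambda\rangle=-\ell$ and $\langle b,\lambda\rangle\in j+\mathbb Z$. Put $\Pi=\Pi_{0,0}$. The vector $e^\lambda$ has weight $\frac12\langle\lambda,\lambda\rangle+\frac n2\langle a,\lambda\rangle$.

**Inverse reduction** [Ad, AKR1, F]. The Miura transformation
$$(\alpha\partial+h_1)\cdots(\alpha\partial+h_n)=\sum_iW^{(i)}(\alpha\partial)^{n-i}$$
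defines strong generators $W^{(2)},\dots,W^{(n)}$ of $W$, with $W^{(0)}=1$ and $W^{(1)}=0$. Regard $\pi_m=(\alpha\partial+a)^m1$ as a polynomial in creation operators, via $\partial^ia\mapsto i!\,a_{-i-1}$. There is a conformal embedding $V\subset A$ with
$$J=b,\qquad E=e^c,\qquad F=\sum_{i=0}^nW^{(i)}\otimes\pi_{n-i}\,e^{-c}.\tag{2.1}$$
Here $F$ has been rescaled, and normally ordered products are nested from the right, as in [FS].

The subalgebra generated by $V$ and $e^{-c}$ contains $\Pi$, so it has the form $W^\circ\otimes\Pi$. By (2.1) it contains every $W^{(i)}$. Hence it is $A$.

**The algebra $W$.** It is rational and $C_2$-cofinite [Ar]. Its weak modules are therefore semisimple [ABD], and its module category is modular [H1]. The lowest weight $h_N$ of a simple module $N$ is rational, and its top space is a line $\mathbb Cx_N$. The eigenvalues $w_i$ of the zero modes of $W^{(i)}$ on $x_N$ satisfy
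$$\sum_iw_i\prod_{p=0}^{n-i-1}(\mu-p\alpha)=\prod_{i=1}^n(\mu-\beta-\xi_i(N)).\tag{2.2}$$
This follows by applying the Miura operator to $z^{\mu/\alpha}$, and it fixes our choice between the two conjugate labellings. The $\xi_i(N)$ are distinct modulo $\mathbb Z$, because their differences are congruent to $mu/v$ with $0<|m|<v$.

Let $\chi_K(N)$ be the scalar by which a loop labelled $K$ acts when it encircles $N$. The functions $\chi_K$, for $K$ simple, are linearly independent. The S-matrix of [FKW, AvE] shows that $\chi_{W(0,s)}(N)$ is the $\mathfrak{sl}_n$-character of highest weight $s$, evaluated at $e^{-2\pi i\xi(N)}$. So the $W(0,s)$ obey the fusion rules of $\widehat{\mathfrak{sl}}_n$ at level $v-n$, and
$$\sum_{d=0}^n(-y)^d\chi_{\Lambda^d}(N)=\prod_{p=1}^n\bigl(1-ye^{-2\pi i\xi_p(N)}\bigr).\tag{2.3}$$
This includes $v=n$, where the numbers $e^{-2\pi i\xi_p}$ are a constant times the $n$-th roots of unity.

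**$A$-modules.** Regularity of $W$ and the usual lattice argument [BDT] give the following.

> **(L)** A weak $A$-module on which $b_0$ is semisimple and the positive Heisenberg modes act locally nilpotently is a direct sum of standard modules.

The category $\mathcal D$ is the product of the module category of $W$ and a pointed category. Degrees and charges add under its tensor product $\otimes$. The monodromy of $\Pi_{\ell,j}$ with $\Pi_{\ell',j'}$ is $e^{-2\pi i(j\ell'+j'\ell+\varepsilon\ell\ell')}$.

For standard $Z$ we have $Z'\cong Z^\vee\otimes W_{n,0}$, where $\vee$ denotes the dual in $\mathcal D$. The operator $\theta=e^{2\pi i(L_0-nJ_0/2)}$ commutes with $V$, and
$$\theta|_{N_{\ell,j}}=\exp2\pi i\bigl(h_N-j\ell+\varepsilon\ell(n-\ell)/2\bigr).\tag{2.4}$$
Spectral flow $\sigma$ is an autoequivalence of both weight $V$-modules and weight $A$-modules. It replaces $E(z),F(z)$ by $z^{-1}E(z),zF(z)$, and $\sigma N_{\ell,j}=N_{\ell+1,j-\varepsilon}$.

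**Tensor categories.** For a module $K$ over a vertex operator algebra $U$, let $C_1(K)$ be the span of the $w_{(-1)}K$ with $w\in U$ of positive weight.

> **(T1)** [Mi, H2] The $C_1$-cofinite grading-restricted generalised $U$-modules form a vertex tensor category, not necessarily abelian. If $K$ is lower bounded and is the image of an intertwining operator from two such modules $K_1,K_2$, then $\dim K/C_1(K)\le\prod_i\dim K_i/C_1(K_i)$.

> **(T2)** [Mc, Theorem 1.1] Consider an abelian braided category with a twist and a simple unit $\mathbf 1$. Suppose it has an anti-equivalence $D$ with natural isomorphisms $\operatorname{Hom}(-\otimes K,\mathbf 1)\cong\operatorname{Hom}(-,DK)$. If $\dim\operatorname{Hom}((DK)^{\otimes m}\otimes K^{\otimes m},\mathbf 1)<m!$ for some $m$, then $K$ is rigid with dual $DK$.

> **(T3)** [HKL, CKM, CMY1] A conformal extension in the direct limit completion of a vertex tensor category is a commutative algebra there. Its vertex algebra modules are its local modules, and the two braided tensor structures agree. See [MN] for completions of non-abelian categories.

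## 3. Pole orders and localisation

Let $G$ be $E$ or $F$. The grading of $V$ by $L_0-nJ_0/2$, respectively $L_0+nJ_0/2$, is nonnegative. In it $G$ has grade zero, and $G_{(i)}$ lowers the grade by $i+1$. Hence the modes of $G$ commute, and each $\operatorname{ad}G_{(m)}$ is locally nilpotent on the modes of $V$. In any weak module, the vectors killed by a power of $G_{(m)}$ therefore form a submodule. On a simple module, $G_{(m)}$ is either injective or locally nilpotent.

Define the *pole order*
$$\ell_G(M)=\inf\{\ell\in\mathbb Z: G_{(m)}\text{ is locally nilpotent on }M\text{ for all }m\ge\ell\}.$$
It does not increase on subquotients, and it is less than $+\infty$ if $M$ is finitely generated. On a standard module of degree $\ell$, the lattice formula for $e^c(z)$ shows that $\ell_E=\ell$ and that $E_{(\ell-1)}$ is bijective.

Both $E_{(-1)}$ and $F_{(-1)}$ are injective on $V$. For $F$, note that the weight $qn/2$ subspace of $V_{-q}$ is spanned by $F_{(-1)}^q\mathbf 1$. It is dual to the corresponding subspace of $V_q$, which contains $e^{qc}$, so it is nonzero.

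**Lemma 3.1.** *Let $M_1,M_2,M_3$ be weight modules, and let $p\ge\ell_G(M_1)$ and $q\ge\ell_G(M_2)$ be integers. If $G_{(p+q)}$ is injective on $M_3$, every logarithmic intertwining operator $\mathcal Y$ of type $\binom{M_3}{M_1\,M_2}$ vanishes.*

*Proof.* The Jacobi identity gives
$$T\,\mathcal Y(x_1,z)x_2=\mathcal Y(T_1x_1,z)x_2+\mathcal Y(x_1,z)T_2x_2,$$
where
$$T=\sum_{i\ge0}\tbinom pi(-z)^iG_{(p+q-i)},\quad T_1=\sum_{i\ge0}\tbinom qiz^{q-i}G_{(p+i)},\quad T_2=\sum_{i\ge0}\tbinom pi(-z)^{p-i}G_{(q+i)}.$$
Each $T_i$ is locally nilpotent on $M_i[z^{\pm1}]$. So a power of $T$ kills $\mathcal Y(x_1,z)x_2$. But $T=G_{(p+q)}+O(z)$ is injective on lower-truncated series. ∎

If $L$ is a simple weight module, there is a nonzero intertwining operator of type $\binom{V}{L'\,L}$, since $V\cong V'$. Lemma 3.1 gives $\ell_G(L)+\ell_G(L')\ge0$. Consequently
$$\ell_E(L)\text{ and }\ell_F(L)\text{ are finite.}\tag{3.1}$$

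Write $Q=E_{(-1)}$.

**Lemma 3.2.** *We have $A=\bigcup_mQ^{-m}V$. If $M$ is a weak $V$-module with $\ell_E(M)\le0$ on which $Q$ is injective, then its $V$-action extends naturally to an $A$-action on $M[Q^{-1}]$.*

*Proof.* Split $E(z)=E_+(z)+E_-(z)$ into its regular and polar parts. Then
$$Y(Qw,z)=E_+(z)Y(w,z)+Y(w,z)E_-(z).$$
For $w\in V$, $x\in M$ and $p,q\ge0$, it follows that
$$Y(Q^pw,z)Q^qx=\sum_{i,m\ge0}\binom pi\binom qm E_+(z)^{p-i}Q^{q-m}\bigl((-\operatorname{ad}Q)^mY(w,z)\bigr)E_-(z)^ix.\tag{3.2}$$
The number of nonzero terms is bounded independently of $p,q$. Since $E_+(z)=Q+O(z)$, the right side makes sense in $M[Q^{-1}]((z))$ for all $p,q\in\mathbb Z$. Its pole order is bounded independently of $p,q$. Each of its coefficients is $Q^{p+q}$ applied to a vector-valued polynomial in $p,q$.

On a standard module of degree zero, $Q$ is bijective and the operation $Y\mapsto E_+Y+YE_-$ is invertible on fields. There (3.2) holds for all integers $p,q$. In particular, $\bigcup_mQ^{-m}V\subset A$ is stable under the modes of $V$ and of $e^{-c}=Q^{-1}\mathbf 1$. So it equals $A$.

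For general $M$, define the action by (3.2). Independence of the presentations $Q^pw$ and $Q^qx$ is a polynomial identity that holds for large $p,q$, and hence for all $p,q$.

Now consider a component of the Jacobi identity for $Q^pw$, $Q^{p'}w'$ and $Q^qx$. Applying (3.2) twice shows that it has boundedly many terms, each equal to $Q^{p+p'+q}$ applied to a polynomial in $p,p',q$. The identity holds for nonnegative exponents, so it holds for all exponents. The vacuum axiom is immediate. ∎

Let $Z$ be standard of degree zero and let $K\subset Z$ be a nonzero $V$-submodule. By (3.2), $K[Q^{-1}]$ is an $A$-submodule, so it equals $Z$. Together with spectral flow, this gives the following for standard $Z$ of any degree:

- any two nonzero $V$-submodules of $Z$ intersect;
- $\operatorname{End}_V(Z)=\mathbb C$, since $V$-endomorphisms are $A$-linear by (3.2);
- every nonzero $V$-submodule $K$ satisfies

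$$\ell_E(K)=\deg Z,\qquad \ell_E(Z/K)<\deg Z.\tag{3.3}$$

**Proposition 3.3.** *Every simple weight module $L$ embeds in a unique standard module, and is a quotient of a standard module.*

*Proof.* By (3.1) and spectral flow we may assume $\ell_E(L)=0$. Then $Q$ is injective, so $L[Q^{-1}]$ is a weak $A$-module. We check the hypothesis of (L).

The operators $J_m$ ($m>0$) and $E_{(m)}$ ($m\ge0$) generate a finite-dimensional space from any vector of $L$, and they lower $L_0-nJ_0/2$. So all sufficiently long products of them kill that vector. The same holds in $L[Q^{-1}]$, because
$$J_mQ^{-p}=Q^{-p}J_m-pQ^{-p-1}E_{(m-1)}.$$
Moreover
$$c(z)=e^{-c}(z)\,\partial E(z)=\sum_{i\ge0}(-1)^iE_+(z)^{-1-i}E_-(z)^i\,\partial E(z).$$
Every term with a negative power of $z$ contains some $E_{(m)}$ with $m\ge0$. Hence the positive modes of $c$ also act locally nilpotently.

By (L), $L[Q^{-1}]$ is a sum of standard modules, and $L$ embeds in one of them. Any standard module containing $L$ has degree zero and equals $L[Q^{-1}]$, which gives uniqueness. For the last assertion, embed $L'$ in a standard module and take contragredients. ∎

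## 4. Finiteness

Let $U=V_0$. It is a simple self-contragredient vertex operator algebra of CFT type. Simplicity of $V$ gives $V_q\cdot V_{-q}=U$. Hence, for a weight module $M$ with charges in $j+\mathbb Z$, the map $K\mapsto K_j$ is a bijection from $V$-submodules of $M$ to $U$-submodules of the charge space $M_j$.

**Proposition 4.1.** *For every simple $W$-module $N$ and every $\lambda\in\mathfrak h$, the $U$-module $N\otimes\mathcal F_\lambda$ is $C_1$-cofinite.*

*Proof.* Let $A_0=W\otimes\mathcal F_0$ and $\bar A=A_0/C_2(A_0)$. The ring $\bar A$ is a quotient of $P=\mathbb C[W^{(2)},\dots,W^{(n)},a,b]$ in which each $W^{(i)}$ is nilpotent. In Steps 1–3 we assume $\langle a,\lambda\rangle\ne0$, and regard $\lambda$ as a point of $\operatorname{Spec}P$ at which $W^{(2)},\dots,W^{(n)}$ vanish.

*Step 1: the image of $U$ in $\bar A$.* Moving $e^c(z)$ past $a_{-i}$ replaces $a_{-i}$ by $a_{-i}-z^{-i}$. So (2.1) shows that the image of $z^nY(E,z)F$ in $\bar A[[z]]$ is
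$$\sum_mf_mz^m=e^{zc}\,\Gamma(z),\qquad \Gamma(z)=\sum_{i=0}^nz^iW^{(i)}g_{n-i}(za),$$
where
$$g_m(y)=\sum_{i=0}^m(-1)^i\binom mi y^{m-i}\prod_{p=0}^{i-1}(1-p\alpha).$$
Each $f_m\in P$ represents an element of $U$ of weight $m$. Since $\alpha$ has denominator $v\ge n$, all coefficients of $g_m$ are nonzero for $m\le n$. We draw two conclusions.

(a) *The differentials of $b$ and of the $f_m$ span the cotangent space at $\lambda$.*

Suppose a tangent vector $\delta$ kills all of them. Then $z\,\delta(c)\,g_n(za)+\delta\Gamma(z)=0$. At $\lambda$ the polynomial $g_n(za)$ has degree exactly $n$ in $z$, while $\deg\delta\Gamma\le n$. So $\delta(c)=0$, and hence $\delta(a)=0$. Now $\sum_iz^i\delta(W^{(i)})g_{n-i}(za)=0$. As $g_m(0)\neq0$, every $\delta(W^{(i)})$ vanishes.

(b) *For some $m\ge1$, both $a^m$ and $a^{m+1}$ are images of homogeneous elements of $U$ modulo $(W^{(2)},\dots,W^{(n)})$.*

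Write $\log(g_n(y)/g_n(0))=\sum_{i\ge1}\gamma_iy^i$, so that $\gamma_1\ne0$. Taking the logarithm of $e^{zc}g_n(za)$ shows that $a^i$ is such an image whenever $i\ge2$ and $\gamma_i\neq0$. Suppose all these $i$ were divisible by some $d>1$. For a primitive $d$-th root of unity $\eta$, we would then have $g_n(\eta y)=g_n(y)e^{\gamma_1(\eta-1)y}$. This is impossible for a polynomial. So these $i$ have greatest common divisor $1$, and (b) follows.

*Step 2: a finite-dimensional algebra.* Let $\mathcal O$ be the universal commutative algebra with a homomorphism $\phi:\bar A\to\mathcal O[[\zeta]]$ such that:

- the constant term of $\phi$ is evaluation at $\lambda$;
- for homogeneous $w\in U$ of positive weight, $\phi(\bar w)$ is a polynomial of degree less than $\operatorname{wt}w$.

Let $\phi_i$ be the vector of coefficients of $\zeta^i$ in the images of the generators of $P$. For $f\in P$, the coefficient of $\zeta^i$ in $\phi(f)$ is $df_\lambda(\phi_i)$ plus a polynomial in $\phi_1,\dots,\phi_{i-1}$. By (a), $\phi_i$ is therefore a polynomial in its predecessors for all large $i$. So $\mathcal O$ is finitely generated.

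At a $\mathbb C$-point of $\mathcal O$, the series $\phi(W^{(i)})$, $i\ge2$, vanish and $\phi(b)$ is constant. By (b), $\phi(a)^m$ and $\phi(a)^{m+1}$ are polynomials, the first of degree less than $m$. Thus $\phi(a)$ is rational, hence polynomial, hence constant. So $\mathcal O$ has at most one point and is finite-dimensional.

*Step 3: generic momentum.* Let $M=N\otimes\mathcal F_0\otimes\mathbb C[\tau]$, with $h_0$ acting as $\tau\langle h,\lambda\rangle$ for $h\in\mathfrak h$. It is graded by the level above $x_0=x_N\otimes\mathbf 1\otimes1$. Write $w_m$ for the mode of $w\in A_0$ that lowers the level by $m$. Filter $M$ by
$$M^{\le p}=\operatorname{span}\Bigl\{\tau^qw^1_{m_1}\cdots w^i_{m_i}x_0:\ q+\operatorname{wt}w^1+\dots+\operatorname{wt}w^i\le p\Bigr\}.$$

The commutator formula shows that all modes commute on $\operatorname{gr}M$. Being cyclic, $\operatorname{gr}M$ is a commutative $\mathbb C[\tau]$-algebra, and the positive modes act on it as zero. The modes of $w_{(-2)}w'$ raise the filtration by at most $\operatorname{wt}w+\operatorname{wt}w'$, so they also act as zero. By the formula for normally ordered products,
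$$\bar w\mapsto\sum_{m\ge0}w_{-m}\zeta^m$$
is a homomorphism $\bar A\to(\operatorname{gr}M)[[\zeta]]$. Its constant term is evaluation at $\tau\lambda$.

The subspace $C_1(M)$, taken over $U$, contains $w_{-m}M$ whenever $w\in U$ and $m\ge\operatorname{wt}w>0$. So the fibre of $\operatorname{gr}(M/C_1(M))$ at $\tau=1$ is a quotient of $\mathcal O$. It therefore vanishes at all large levels.

Each level of $\operatorname{gr}(M/C_1(M))$ is a finitely generated graded $\mathbb C[\tau]$-module. If its fibre at $1$ vanishes, it is finite-dimensional. Hence every large level of $M/C_1(M)$ is finite-dimensional, and is supported at finitely many values of $\tau$. It follows that $N\otimes\mathcal F_{\tau\lambda}$ is $C_1$-cofinite for all but countably many $\tau\in\mathbb C$.

*Step 4: arbitrary momentum.* There is a surjective intertwining operator from $N\otimes\mathcal F_{\lambda_1}$ and $W\otimes\mathcal F_{\lambda_2}$ to $N\otimes\mathcal F_{\lambda_1+\lambda_2}$. If $\langle a,\lambda\rangle\neq0$, write $\lambda=\tau\lambda+(1-\tau)\lambda$ with $\tau$ outside a countable set, and apply (T1). Any other $\lambda$ is a sum of two vectors of this kind, so (T1) applies again. ∎

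In particular, standard modules are finitely generated over $V$.

**Proposition 4.2.** *Every $M\in\mathcal C$ has finite length.*

*Proof.* We may assume that the charges of $M$ lie in one class $j$. Every simple module of this charge is the unique simple submodule of some $N_{\ell,j}=\sigma^\ell N_{0,j+\varepsilon\ell}$. Since $\varepsilon$ is rational, these simple modules lie in finitely many spectral flow orbits. The function $\ell_E+\ell_F$ is constant on orbits and finite by (3.1). So it is at least some constant $-C$ on them.

Every simple subquotient $L$ of $M$ therefore satisfies
$$-C-\ell_F(M)\le\ell_E(L)\le\ell_E(M).$$
By (3.3), only finitely many $L$ occur. Choose a nonzero joint $(J_0,L_0)$-weight space in each. The total dimension of the corresponding generalised weight spaces is additive, finite on $M$, and positive on every nonzero subquotient. It bounds the length of $M$. ∎

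Propositions 3.3 and 4.2 prove the first two assertions of part 1. Call a charge *irrational* if it does not lie in $\mathbb Q/\mathbb Z$.

**Proposition 4.3.** *An object of $\mathcal C$ of irrational charge is a direct sum of standard modules, and these are simple over $V$.*

*Proof.* On an indecomposable module, $\theta$ has a single eigenvalue. By (2.4) and irrationality, all composition factors then have the same $\ell_E$. For a standard module, (3.3) now forces simplicity.

For a general indecomposable $M$, apply spectral flow so that all composition factors are standard of degree zero. Then $Q$ is bijective and $\ell_E(M)=0$. By Lemma 3.2, $M$ is an $A$-module. Its charge spaces are lower bounded, so (L) applies. ∎

## 5. The tensor category

Let $\mathcal U$ be the category of $U$-modules that are finite direct sums of charge spaces of objects of $\mathcal C$. By §4 it is closed under submodules, quotients and contragredients. Its objects are $C_1$-cofinite by Propositions 3.3, 4.1 and 4.2, since $C_1$-cofiniteness passes to quotients and extensions.

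**Lemma 5.1.** *$\mathcal U$ is closed under the product $\boxtimes_U$ of (T1).*

*Proof.* Let $K=V_q\boxtimes_UV_{-q}$, and let $f:K\to U$ be the multiplication map, which is surjective. Associativity of $V$ gives $f\boxtimes1=1\boxtimes f$ as maps $K\boxtimes_UK\to K$. That is,
$$Y(f(x),z)x'=e^{zL_{-1}}Y(f(x'),-z)x .$$
Taking $f(x)=0$ and $f(x')=\mathbf 1$ gives $x=0$. So $f$ is an isomorphism and $V_q$ is invertible.

For $M\in\mathcal C$, associativity now shows that the action maps $V_q\boxtimes_UM_j\to M_{j+q}$ are isomorphisms. The vertex operators of $M$ involve only integral powers of $z$. Hence $V_q$ has trivial monodromy with $M_j$.

By the hexagon identities, $V_q$ has trivial monodromy with any product $T=M_j\boxtimes_U\tilde M_{j'}$. So the induced module $\bigoplus_qV_q\boxtimes_UT$ is local, and is a weight $V$-module. It is generated by its charge space $T$, which is $C_1$-cofinite and hence finitely generated. Thus the induced module lies in $\mathcal C$, and $T\in\mathcal U$. ∎

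*Proof of part 2.* The category $\mathcal U$ is an abelian vertex tensor category with simple self-contragredient unit. Contragredients supply the functor $D$ in (T2), by [ALSW].

A homomorphism $T\to U$ is determined by its composite with the projection onto $\mathbb C\mathbf 1$, because $U$ is simple. This composite kills $C_1(T)$, so $\dim\operatorname{Hom}(T,U)\le\dim T/C_1(T)$. For $T=(K')^{\boxtimes m}\boxtimes K^{\boxtimes m}$, this bound grows at most exponentially in $m$, by (T1). Hence $\mathcal U$ is rigid by (T2).

Apply (T3) to $U\subset V$ in the direct limit completion of $\mathcal U$. The proof of Lemma 5.1 shows that $\mathcal C$ consists exactly of the induced modules $V\boxtimes_UK$ with $K\in\mathcal U$. Induction is monoidal. So $\mathcal C$ is closed under fusion and is rigid, with duals given by contragredients. ∎

The automorphism $\theta$ is a twist on $\mathcal C$, since $e^{2\pi iL_0}$ is a twist on $\mathcal U$ and charges add.

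By Proposition 4.3, a standard module $Z$ of irrational charge is projective and injective. By rigidity, so is $M\boxtimes Z$ for every $M\in\mathcal C$. Since $M\boxtimes Z'\boxtimes Z$ surjects onto $M$, the category $\mathcal C$ has enough projectives.

## 6. Reconstruction

By (T3), $A$ is a commutative algebra in $\mathcal C$. Let $(\mathcal C_A,\otimes)$ be its category of modules. By (L), the local modules form $\mathcal D$.

We write $R$ for braidings and recall the following constructions [Sch, CLR]. The functor $\operatorname{Ind}M=M\boxtimes A$ is exact and monoidal, and $\operatorname{Ind}M\otimes T\cong M\boxtimes T$. For $T\in\mathcal C_A$ and $Z\in\mathcal D$, the braiding descends to $R_{T,Z}:T\otimes Z\to Z\otimes T$. The *relative centre* $\mathcal Z$ consists of the objects in the Drinfeld centre of $\mathcal C_A$ whose half-braiding with $\mathcal D$ is this map. Induction lifts to a braided functor $\mathcal C\to\mathcal Z$.

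**Lemma 6.1.** *Every $T\in\mathcal C_A$ has a finite filtration in which $T^{\le m}/T^{\le m-1}$ is an object of $\mathcal D$ of degree $m$.*

*Proof.* Decompose $T$ by charge and tensor with a suitable invertible $W_{0,j}$. We may then assume that the charge of $T$ is irrational. As a $V$-module, $T=\bigoplus_mT_m$, where $T_m$ is a sum of standard modules of degree $m$.

Lemma 3.1 gives $\operatorname{Hom}_V(T_m\boxtimes A,T_{m'})=0$ for $m'>m$. So $T^{\le m}=\bigoplus_{i\le m}T_i$ is an $A$-submodule.

The quotient $T_m$ now carries two $A$-actions: the one coming from $T$ and its standard one. They agree on $V$, so their difference factors through a map $T_m\boxtimes(A/V)\to T_m$. By (3.3), $\ell_E(A/V)\le-1$. This map therefore vanishes by Lemma 3.1. ∎

The submodule $T^{\le m}$ is the largest one whose composition factors have degree at most $m$. So the filtration is functorial, and $\operatorname{gr}:\mathcal C_A\to\mathcal D$ is exact and faithful. Put $\Phi=\operatorname{gr}\circ\operatorname{Ind}$.

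**Lemma 6.2.** *There is a Hopf algebra $B$ in $\mathcal D$ and a tensor equivalence between $\mathcal C_A$ and the category of $B$-modules in $\mathcal D$, under which $\operatorname{gr}$ is the forgetful functor. Moreover,*
$$B=\bigoplus_{d=0}^nB_{-d},\qquad B_0=A,\qquad B_{-n}=W_{-n,0},$$
*where $B_{-d}$ has degree $-d$ and charge $0$. For every standard $Z$ we have $\Phi Z\cong B\otimes Z$.*

*Proof.* Objects of $\mathcal D$ and induced modules have duals, so they are flat on both sides. There are enough projectives of the form $\operatorname{Ind}P$, so $\operatorname{Tor}$ is defined and balanced. Extensions of flat objects are flat. By Lemma 6.1, $\otimes$ is therefore exact in each variable. It follows that $\operatorname{gr}$ is monoidal. It is the identity on $\mathcal D$, and by naturality it preserves the maps $R_{T,Z}$.

For standard $Z$, the exact functor $\operatorname{Hom}(Z,\operatorname{gr}-)$ is represented by the projective cover $P(Z)$. So $\operatorname{gr}$ has a left adjoint $P$. This adjoint commutes with the right action of $\mathcal D$, because $\mathcal D$ is rigid. By Beck's theorem, $\mathcal C_A$ is the category of modules over $B=\operatorname{gr}P(A)$. The monoidal structure of $\operatorname{gr}$, being compatible with $R_{T,Z}$, makes $B$ a bialgebra in $\mathcal D$. This is braided Tannaka reconstruction; compare [CLR, §4] and [CL].

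Let $Z$ be standard of irrational charge. Then $\operatorname{Ind}Z$ is projective, and $\operatorname{Hom}_A(\operatorname{Ind}Z,\tilde Z)=\operatorname{Hom}_V(Z,\tilde Z)$ for every standard $\tilde Z$. Hence
$$\operatorname{Ind}Z=P(Z)=B\otimes Z.\tag{6.1}$$

Now take $Z$ invertible as well. As a $V$-module, the kernel of $\operatorname{Ind}Z\to Z$ is $Z\boxtimes(A/V)$. By Lemma 3.1, its summands have degree less than $\deg Z$. Thus $B$ has charge zero, lies in degrees at most zero, and has $B_0=A$. A connected graded bialgebra is a Hopf algebra with invertible antipode.

Since $\Phi$ preserves duals and $Z'=Z^\vee\otimes W_{n,0}$, equation (6.1) gives $B\otimes W_{n,0}\cong B^\vee$. So the lowest degree of $B$ is $-n$, and $B_{-n}=W_{-n,0}$.

Finally, let $\tilde Z$ be any standard module. Choose the invertible $Z$ so that $\tilde Z\otimes Z$ also has irrational charge. The isomorphism $\tilde Z\boxtimes Z\cong Z\boxtimes\tilde Z$ and Proposition 4.3 give $\Phi\tilde Z\otimes Z\cong\Phi Z\otimes\tilde Z$. Cancelling $Z$ finishes the proof. ∎

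Consequently $\mathcal C_A$ is rigid, and $\mathcal Z\simeq{}^B_B\mathcal{YD}(\mathcal D)$ by [Be, La]. We identify $B$ in §7.

**Lemma 6.3.** *The pivotal structure on $\mathcal C$ defined by $\theta$ extends along $\operatorname{Ind}$ to $\mathcal C_A$.*

*Proof.* By (2.4), $\theta$ is trivial on $A$ and on $A'=W_{n,0}$. So both the left and the right curl on $A$ are trivial.

Transport the left and right duality data from $\mathcal C$ to induced modules. The maps between induced modules whose left and right transposes agree are closed under composition and tensor product, and they include every $\operatorname{Ind}(f)$. Every map $\operatorname{Ind}M\to\operatorname{Ind}\tilde M$ has the form $(1\otimes m_A)\circ\operatorname{Ind}(f)$, where $f:M\to\tilde M\boxtimes A$ and $m_A:\operatorname{Ind}A\to A$ is multiplication. It therefore suffices to check $m_A$.

Restrict the two transposes $A\to\operatorname{Ind}A'$ of $m_A$ to $V$. One is the coevaluation $V\to A'\boxtimes A$. The other is the coevaluation $V\to A\boxtimes A'$ followed by a crossing. They differ by a curl on $A$, so they agree.

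The pivotal isomorphism is thus natural on induced modules. It extends to $\mathcal C_A$, and stays monoidal, because every module is a cokernel of a map between induced modules. ∎

The centre of a pivotal category is pivotal. So $\mathcal Z$ has a twist, and $\operatorname{Ind}:\mathcal C\to\mathcal Z$ preserves twists.

**Proposition 6.4.** *The functor $\operatorname{Ind}:\mathcal C\to{}^B_B\mathcal{YD}(\mathcal D)$ is an equivalence.*

*Proof.* We first treat irrational charges. On a Yetter–Drinfeld module $T$, the nontrivial components of the action lower the degree, and those of the coaction raise it. So the top-degree component $T_{\rm top}$ is coinvariant.

By (6.1), $\operatorname{Ind}Z$ is freely generated over $B$ by its top component $Z$. The Yetter–Drinfeld condition determines the coaction on $B\cdot Z$ from that on $Z$. Hence every map $Z\to T_{\rm top}$ in $\mathcal D$ extends to a Yetter–Drinfeld map $\operatorname{Ind}Z\to T$.

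A nonzero proper subobject of $\operatorname{Ind}Z$ would thus give a nonzero map $\operatorname{Ind}\tilde Z\to\operatorname{Ind}Z$ with $\deg\tilde Z<\deg Z$. This is impossible, since the twists differ by (2.4). So the $\operatorname{Ind}Z$ are simple. They are pairwise nonisomorphic, and every simple object of irrational charge is one of them.

If $T$ is indecomposable, its composition factors have the same twist, hence the same top degree. Then $\operatorname{Ind}T_{\rm top}\to T$ is surjective, so $T$ is semisimple. Therefore $\operatorname{Ind}$ is an equivalence in every irrational charge.

Now fix any charge $j$, and choose a standard $Z$ whose charge added to $j$ is irrational. For $M_1,M_2$ of charge $j$, the functor $\operatorname{Ind}$ is bijective on
$$\operatorname{Hom}(M_1,M_2\boxtimes Z\boxtimes Z')\cong\operatorname{Hom}(M_1\boxtimes Z,M_2\boxtimes Z).$$
In both categories, coevaluation embeds any object in its product with $Z\boxtimes Z'$, respectively $\operatorname{Ind}(Z\boxtimes Z')$. Applying this again to the cokernel exhibits the object as the kernel of a map between two such products. Left exactness now gives full faithfulness.

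Finally, for $T\in\mathcal Z$ of charge $j$, the object $T\otimes\operatorname{Ind}Z$ lies in the image, and hence so does $T\otimes\operatorname{Ind}(Z\boxtimes Z')$. The image of a full exact functor is closed under kernels, so it contains $T$. ∎

## 7. Determining the Hopf algebra

We show that one Hopf link is a polynomial of degree at most $n$, and then find $n$ of its zeros.

**Lemma 7.1.** *If $j+\varepsilon\ell\equiv\beta+\xi_i(N)\pmod{\mathbb Z}$ for some $i$, then $N_{\ell,j}$ is not simple over $V$.*

*Proof.* By spectral flow, take $\ell=1$. Use the grading $L_0+(1-n/2)J_0$, in which $E$ and $F$ have weights $1$ and $n-1$. The module is then lower bounded, and its top space is spanned by the vectors $x_N\otimes e^\lambda$. By (2.1) and (2.2), the zero mode of $F$ sends $x_N\otimes e^\lambda$ to
$$\prod_i\bigl(\langle a,\lambda\rangle-\beta-\xi_i(N)\bigr)\;x_N\otimes e^{\lambda-c}.$$
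Since $\langle a,\lambda\rangle$ runs through $j+\varepsilon+\mathbb Z$, this vanishes for some $\lambda$. No other strong generator lowers the charge. So the vectors $x_N\otimes e^{\lambda+mc}$, $m\ge0$, span a proper submodule of the top space for the Zhu algebra. ∎

For $M,K\in\mathcal C$, let $H_M(K)\in\operatorname{End}(K)$ be the partial trace over $M$ of $R_{M,K}R_{K,M}$. It is natural in $K$ and factors through $K\boxtimes M\boxtimes M'$.

Define $H^{\mathcal D}$ in the same way in $\mathcal D$, using the pivotal structure restricted from $\mathcal C_A$. The functor $\Phi$ preserves partial traces. Indeed $\operatorname{Ind}$ does by Lemma 6.3, and $\operatorname{gr}$ does by naturality of the pivotal structure.

**Lemma 7.2.** *Let $Z$ be standard. Then $H_M(Z)=H^{\mathcal D}_{\Phi M}(Z)$ as scalars. If $H^{\mathcal D}_B(Z)\neq0$, then $Z$ is simple and projective in $\mathcal C$.*

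*Proof.* Since $\operatorname{End}_V(Z)=\mathbb C$, we may compute $H_M(Z)$ on the top component $Z$ of $\Phi Z$. The Yetter–Drinfeld braiding is the braiding of $\mathcal D$ plus terms that raise the degree of its first argument and lower that of its second.

In the first braiding, these extra terms vanish on $Z\otimes\Phi M$, because $Z$ has top degree. In the second, they have no component in $Z\otimes\Phi M$. This proves the formula.

Take $M=W_{0,j_0}$ with $j_0$ irrational. Then $\Phi M=B\otimes M$ with $M$ invertible in $\mathcal D$. So $H_M(Z)$ is a nonzero multiple of $H_B^{\mathcal D}(Z)$.

Suppose this scalar is nonzero. By naturality, $H_M$ is then invertible on the socle $L$ of $Z$. So $L$ is a summand of the projective and injective module $L\boxtimes M\boxtimes M'$. As $Z$ is indecomposable, $Z=L$. ∎

**Proposition 7.3.** *We have $B_{-d}\cong\Lambda^d_{-d,0}$ for $0\le d\le n$.*

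*Proof.* Write $B_{-d}=\bigoplus_Km_{d,K}\,K_{-d,0}$, where $K$ runs over the simple $W$-modules.

The pivotal structure of $\mathcal D$ differs from the standard one by a monoidal automorphism of the identity functor. Let $\psi(Z)\in\mathbb C^\times$ be its value on a simple object $Z$. For $Z=N_{\ell,j}$ and $y=e^{2\pi i(j+\varepsilon\ell)}$, the monodromy formula of §2 gives
$$H_B^{\mathcal D}(Z)=\sum_{d=0}^ny^d\sum_Km_{d,K}\,\psi(K_{-d,0})\,\chi_K(N).$$

For fixed $N$, this is a polynomial in $y$ of degree at most $n$ with constant term $1$. By Lemmas 7.1 and 7.2, it vanishes at the $n$ distinct points $e^{2\pi i(\beta+\xi_p(N))}$. Therefore
$$H_B^{\mathcal D}(N_{\ell,j})=\prod_{p=1}^n\Bigl(1-e^{2\pi i(j+\varepsilon\ell-\beta-\xi_p(N))}\Bigr).\tag{7.1}$$

Compare this with (2.3) and use the linear independence of the $\chi_K$. If $v=n$, we get $B_{-d}=0$ for $0<d<n$, as required.

If $v>n$, we find that $B_{-d}$ is a sum of $m_d$ copies of $\Lambda^d_{-d,0}$, where
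$$m_d\,\psi(\Lambda^d_{-d,0})=(-e^{-2\pi i\beta})^d.$$
Since $\Lambda^d_{-d,0}$ occurs in $X^{\otimes d}$, we have $\psi(\Lambda^d_{-d,0})=\psi(X)^d$. Hence $m_d=m_1^d$. Lemma 6.2 gives $m_n=1$, so every $m_d$ equals $1$. ∎

Equation (7.1) and Lemmas 7.1 and 7.2 complete the proof of part 1.

*Proof of part 3.* By Propositions 6.4 and 7.3, it remains to show that $B$ is the Nichols algebra $\mathfrak B(X)$. For $v=n$ this is clear, since $B=A\oplus X$.

Let $v>n$. The subalgebra of $B$ generated by the primitive object $X=B_{-1}$ surjects onto $\mathfrak B(X)$. Let $m$ be the largest integer with $\mathfrak B^m(X)\ne0$. Each $B_{-d}$ is simple. So for $d\le m$ it is generated by $X$ and is isomorphic to $\mathfrak B^d(X)$. We must show that $m=n$.

The component $\mathfrak B^m(X)$ consists of integrals, so it is invertible [BKLT]. If $v\ge n+2$ and $0<d<n$, then $\Lambda^d\boxtimes_W\Lambda^1$ has two simple summands, so $\Lambda^d$ is not invertible. Hence $m=n$ in this case.

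If $v=n+1$, then $X$ is invertible, and its self-braiding is a root of unity of order $m+1$. Suppose $m<n$. Then $B_{-m-1}\cong X^{\otimes(m+1)}$ has trivial self-braiding. There are two cases.

- If the product $X^{\otimes(m+1)}\to B$ is nonzero, then $B_{-m-1}$ is primitive, by the quantum binomial formula.
- If it is zero, then the dual of $B_{-m-1}$ is primitive in $B^\vee$.

An invertible primitive subobject with trivial self-braiding has all powers nonzero: the $p$-fold product followed by the $p$-fold reduced coproduct is $p!$ times the identity. In either case this contradicts the finite length of $B$. So $m=n$. ∎

*Proof of part 4.* For standard $Z,\tilde Z$ we have $Z\boxtimes\tilde Z\cong\operatorname{Ind}Z\otimes\tilde Z$. By Lemmas 6.1 and 6.2, this module has a filtration with associated graded $B\otimes Z\otimes\tilde Z$. Proposition 7.3 gives the stated quotients. Standard modules that are simple over $V$ are projective, which gives the splitting. ∎

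*Proof of the Corollary.* Rigidity and exactness follow from part 2. In the notation of [FR], our $E$ is $G^-$, our $J$ is the negative of theirs, and $\varepsilon=2\kappa$. Their standard modules are
$$\widetilde{\mathcal R}^{\ell}_{[j],[\lambda]}=(\mathcal W_{[\lambda]})_{\ell+2,\,-j-2\kappa\ell}.$$
Part 4 therefore gives
$$\bigl[\widetilde{\mathcal R}^{\ell}_{[j],[\lambda]}\boxtimes\widetilde{\mathcal R}^{\ell'}_{[j'],[\lambda']}\bigr]=\sum_{d=0}^3\sum_{[\lambda'']}\bigl[\Lambda^d\boxtimes_W\mathcal W_{[\lambda]}\boxtimes_W\mathcal W_{[\lambda']}:\mathcal W_{[\lambda'']}\bigr]\;\bigl[\widetilde{\mathcal R}^{\ell+\ell'+2-d}_{[j+j'+2\kappa(d-2)],[\lambda'']}\bigr].$$
Fusion with $\Lambda^1$ shifts the label $s'$ of $\lambda'$ by the weights $\omega_{i+1}-\omega_i$, $i\in\mathbb Z_3$. Fusion with $\Lambda^2$ shifts it by their negatives. In both cases, labels outside the alcove are dropped. So this is exactly [FR, Main Theorem 4], which is the evaluation of the Verlinde integral in their Conjecture 1. ∎

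## References

- [ABD] T. Abe, G. Buhl, C. Dong, *Rationality, regularity, and $C_2$-cofiniteness*, Trans. AMS 356 (2004).
- [ACK] T. Arakawa, T. Creutzig, K. Kawasetsu, *Weight representations of affine Kac–Moody algebras and small quantum groups* (2023).
- [Ad] D. Adamović, *Realizations of simple affine vertex algebras and their modules: the cases $\widehat{sl(2)}$ and $\widehat{osp(1,2)}$*, Comm. Math. Phys. 366 (2019).
- [AKR1] D. Adamović, K. Kawasetsu, D. Ridout, *A realisation of the Bershadsky–Polyakov algebras and their relaxed modules*, Lett. Math. Phys. 111 (2021).
- [AKR2] D. Adamović, K. Kawasetsu, D. Ridout, *Weight module classifications for Bershadsky–Polyakov algebras*, arXiv:2303.03713.
- [ALSW] R. Allen, S. Lentner, C. Schweigert, S. Wood, *Duality structures for module categories of vertex operator algebras and the Feigin Fuchs boson* (2021).
- [Ar] T. Arakawa, *Rationality of W-algebras: principal nilpotent cases*, Ann. of Math. 182 (2015); *Associated varieties of modules over Kac–Moody algebras and $C_2$-cofiniteness of W-algebras*, IMRN (2015).
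- [AvE] T. Arakawa, J. van Ekeren, *Modularity of relatively rational vertex algebras and fusion rules of principal affine W-algebras*, Comm. Math. Phys. 370 (2019).
- [AW] R. Allen, S. Wood, *Bosonic ghostbusting*, Comm. Math. Phys. (2022).
- [BDT] S. Berman, C. Dong, S. Tan, *Representations of a class of lattice type vertex algebras*, J. Pure Appl. Algebra 176 (2002).
- [Be] Yu. Bespalov, *Crossed modules and quantum groups in braided categories*, Appl. Categ. Structures 5 (1997).
- [BKLT] Yu. Bespalov, T. Kerler, V. Lyubashenko, V. Turaev, *Integrals for braided Hopf algebras*, J. Pure Appl. Algebra 148 (2000).
- [C1] T. Creutzig, *Tensor category of weight modules of admissible affine $\mathfrak{sl}_2$*, J. London Math. Soc. (2024).
- [C2] T. Creutzig, *Resolving Verlinde's formula of logarithmic CFT*, arXiv:2411.11383.
- [CKM] T. Creutzig, S. Kanade, R. McRae, *Tensor categories for vertex operator superalgebra extensions*, Mem. AMS (2024).
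- [CL] T. Creutzig, S. Lentner, *Affine $\mathfrak{sl}_2$ at admissible levels and quantum $\mathfrak{sl}_{2|1}$*, arXiv:2609.12895.
- [CLR] T. Creutzig, S. Lentner, M. Rupert, *An algebraic theory for logarithmic Kazhdan–Lusztig correspondences* (2023).
- [CMY1] T. Creutzig, R. McRae, J. Yang, *Direct limit completions of vertex tensor categories*, arXiv:2006.09711.
- [CMY2] T. Creutzig, R. McRae, J. Yang, *Ribbon categories of weight modules for affine $\mathfrak{sl}_2$ at admissible levels* (2024).
- [CMY3] T. Creutzig, R. McRae, J. Yang, *Rigid tensor structure on big module categories for some W-(super)algebras in type A*, Comm. Math. Phys. (2023).
- [F] Z. Fehily, *Subregular W-algebras of type A*, arXiv:2111.05536.
- [FKR] Z. Fehily, K. Kawasetsu, D. Ridout, *Classifying relaxed highest-weight modules for admissible-level Bershadsky–Polyakov algebras*, Comm. Math. Phys. 385 (2021).
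- [FKW] E. Frenkel, V. Kac, M. Wakimoto, *Characters and fusion rules for W-algebras via quantized Drinfeld–Sokolov reduction*, Comm. Math. Phys. 147 (1992).
- [FR] Z. Fehily, D. Ridout, *Modularity of Bershadsky–Polyakov minimal models*, Lett. Math. Phys. 112 (2022).
- [FS] B. Feigin, A. Semikhatov, *$W^{(2)}_n$ algebras*, Nucl. Phys. B 698 (2004).
- [H1] Y.-Z. Huang, *Rigidity and modularity of vertex tensor categories*, Commun. Contemp. Math. 10 (2008).
- [H2] Y.-Z. Huang, *$C_1$-cofiniteness and vertex tensor categories*, arXiv:2509.20737.
- [HKL] Y.-Z. Huang, A. Kirillov Jr., J. Lepowsky, *Braided tensor categories and extensions of vertex operator algebras*, arXiv:1406.3420.
- [KW] V. Kac, M. Wakimoto, *Quantum reduction and representation theory of superconformal algebras*, Adv. Math. 185 (2004).
- [La] R. Laugwitz, *The relative monoidal center and tensor products of monoidal categories*, Commun. Contemp. Math. 22 (2020).
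- [Ma] O. Mathieu, *Classification of irreducible weight modules*, Ann. Inst. Fourier 50 (2000).
- [Mc] R. McRae, *Rigidity for pivotal braided r-categories of moderate growth and applications to vertex operator algebras*, arXiv:2611.17732.
- [Mi] M. Miyamoto, *$C_1$-cofiniteness and fusion products for vertex operator algebras* (2013).
- [MN] R. McRae, C. Negron, *Cocompletions for non-abelian vertex tensor categories*, arXiv:2606.07987.
- [NORW] H. Nakano, F. Orosz Hunziker, A. Ros Camacho, S. Wood, *Fusion rules and rigidity for weight modules over the simple admissible affine $\mathfrak{sl}(2)$ and $N=2$ superconformal vertex operator superalgebras* (2024).
- [Sch] P. Schauenburg, *The monoidal center construction and bimodules*, J. Pure Appl. Algebra 158 (2001).
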